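\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\RN}{\mathbb R}
\newcommand{\IN}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\ii}{\mathbf i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Escaping orbits fill no open set in the Newtonian $N$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For any number of bodies and any masses, we prove that no open set of initial values of the Newtonian $N$-body problem consists of non-collision singularities or superhyperbolic motions. In the plane and in space we also show that a Baire generic solution exists for all positive times, away from the closure of the initial values that lead to a collision of three or more bodies. Both results come from a bound on the speed at which a closed Lagrangian family of orbits can cross a large sphere. We do not prove that the singular set has measure zero.
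\end{abstract}

\section{Introduction}

The motion of $N\geq2$ gravitating points with masses $m_i>0$ and positions $q_i\in\RN^d$, $d\geq2$, is governed by
\begin{equation}\label{newton}
\ddot q_i=\sum_{j\neq i}m_j\frac{q_j-q_i}{|q_j-q_i|^3},\qquad i=1,\dots,N.
\end{equation}
Let $\cP$ be the space of initial values $x=(q,p)$, where $p_i=m_i\dot q_i$ and the $q_i$ are distinct. Let $[0,T(x))$ be the maximal forward interval of existence of the solution $q(t;x)$. If $T(x)<\infty$, then by von Zeipel's theorem (see \cite{McGehee}) either
\begin{align*}
&(i)\ \ q(t;x)\text{ converges as }t\to T(x)&&\text{(a collision)}\\
\text{or}\quad&(ii)\ q(t;x)\text{ is unbounded}&&\text{(a non-collision singularity)}.
\end{align*}
Painlev\'e excluded $(ii)$ for three bodies. Examples were found by Xia \cite{Xia} for five bodies in space, by Gerver \cite{Gerver} for many bodies in the plane, and by Xue \cite{Xue} for four bodies in the plane. There is a similar alternative if $T(x)=\infty$. Marchal and Saari \cite{MarchalSaari} showed that the size of the system is then either $O(t)$, or its ratio to $t$ tends to infinity. The latter motions are called superhyperbolic.

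How large is the set of such orbits? Saari proved that the initial values leading to $(i)$ form a set of measure zero \cite{Saari73} and of first category \cite{Saari75}; see Fleischer and Knauf \cite{FKcoll} for general potentials and all $d\geq2$. For $N=4$, Saari \cite{Saari77} showed that $(ii)$ has measure zero as well. To extend this to all $N$ is the first problem on Simon's list \cite{Simon}, where the opposite possibility, an \emph{open} set of non-global solutions, is also recorded. The most general result known to us is the recent one of Quaschner \cite{Quaschner}. It gives measure zero for those singular orbits whose diverging subsystems have at most four bodies. We know of no earlier result that excludes an open set of non-collision singularities for general $N$. This is the question settled here.

Our starting point is the work of Schlie\ss auf \cite{Schliessauf} on forced superlinear oscillators, which builds on Kunze and Ortega \cite{KunzeOrtega} and Dolgopyat \cite{Dolgopyat}. There, time and energy are taken as conjugate coordinates on a section. The resulting map preserves area, the area that can cross a high energy level in one step tends to zero, and so no positive area can escape. In one degree of freedom, area is both a volume and an action $\oint p\,dq$. Arguments of this type in celestial mechanics \cite{FKcoll,FKwand} use volume, which is hard to control when many bodies are fast. We use the action instead. A system of bounded energy can expand with a large speed $v$ only if some pair is bound with energy of order $v^2$. The action of such a pair is of order $1/v$, whatever the other bodies do. Symplectic rigidity then prevents a family of orbits of fixed action from passing through the section.

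Write $\|q\|^2=\sum m_i|q_i|^2$ and define the escaping set
\begin{equation}\label{escaping}
\mathcal E=\Big\{x\in\cP:\ \sup_{0\leq t<T(x)}\frac{\|q(t;x)\|}{1+t}=\infty\Big\}.
\end{equation}
It consists of the non-collision singularities and the superhyperbolic motions. Here is a short form of our first result; the quantitative version is Theorem \ref{main1}.

\begin{thm}\label{short1}
For all $N\geq2$, $d\geq2$ and all masses, $\mathcal E$ has no interior point.
\end{thm}

The non-escaping orbits provided by this theorem might end in a collision. Our second result shows that binary collisions, simultaneous or not, are no obstacle to finding global solutions. Let $\Delta(q)$ be the smallest diameter of a set of three bodies. Let $\cT$ be the set of $x\in\cP$ for which there are $x^\nu\to x$ and bounded times $t_\nu<T(x^\nu)$ such that
\begin{equation}\label{triple}
\sup_\nu\max_{0\leq t\leq t_\nu}\|q(t;x^\nu)\|<\infty,\qquad \Delta(q(t_\nu;x^\nu))\to0 .
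\end{equation}
Informally, the orbit of $x$, continued through binary collisions, runs into a collision of at least three bodies.

\begin{thm}\label{short2}
Let $d\in\{2,3\}$. For all $N\geq3$ and all masses, the set of $x\in\cP\setminus\overline{\cT}$ with $T(x)<\infty$ is of first category.
\end{thm}

\begin{rmk}
These results fall short of Simon's problem in two ways. They give no bound on the Lebesgue measure of the singular set. They also leave room for an open set of non-global solutions in which $\cT$ is dense.
\end{rmk}

The paper is organized as follows. Section \ref{sec lagr} states the theorem of Polterovich and Chekanov that takes the place of the recurrence theorem used in \cite{Schliessauf}. In Section \ref{sec trans} we replace \eqref{newton} by smooth models on a manifold $X$ and pass to time-energy coordinates on a large sphere $\Sigma_R\subset X$:
\[
L\subset T^*X\ \overset{\cS}{\longrightarrow}\ T^*(\Sigma_R\times\RN).
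\]
We show that $\cS(L)$ is displaced by a function of size $1/v$ if all orbits starting on $L$ cross the sphere with speed at least $v$. Section \ref{sec radial} proves that an orbit which once expands fast keeps doing so. Section \ref{sec binary} constructs a model that follows Newton's equations through binary collisions. The two theorems are restated and proved in Section \ref{sec proof}.

\section{A theorem about Lagrangian submanifolds}\label{sec lagr}

Let $M$ be a manifold and $\alpha>0$. We call $L\subset T^*M$ \emph{$\alpha$-rational} if it is a nonempty compact embedded Lagrangian submanifold without boundary, and the integral of the canonical one-form over every loop in $L$ lies in $\alpha\IN$. An example in $T^*\RN^n$ is a product of $n$ circles of area $\alpha$, one in each plane of conjugate coordinates. Hence every nonempty open subset of $\cP$ contains an $\alpha$-rational torus for some $\alpha>0$.

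For $F\in\mathcal C^\infty(M)$, let $L+dF$ be the image of $L$ under fibrewise translation by $dF$. The following is a special case of results of Polterovich \cite{Polterovich} and Chekanov \cite{Chekanov}, which rest on Gromov's holomorphic curves \cite{Gromov}.

\begin{thm}\label{rigidity}
If $L\subset T^*M$ is $\alpha$-rational and $L\cap(L+dF)=\emptyset$, then $\sup_M|F|\geq\alpha/4$.
\end{thm}

The published statement concerns a closed Lagrangian submanifold $L$ of a geometrically bounded symplectic manifold, such as the cotangent bundle of a closed manifold. If the areas of all discs with boundary on $L$ lie in $\alpha\IN$, then every compactly supported Hamiltonian whose time-one map displaces $L$ has Hofer norm at least $\alpha/2$. For an autonomous Hamiltonian this norm is the oscillation.

To obtain the form above, choose a compact smooth domain in $M$ whose interior contains the projection of $L$. Cut off $F$ near its boundary and replace $M$ by the double of the domain. Translation by $dF$ is the time-one map of the Hamiltonian $-F$. After a cut-off at large momenta, this Hamiltonian has compact support, still displaces $L$, and has oscillation at most $2\sup|F|$. The condition on discs follows from Stokes' theorem.

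\section{Transformation of the problem}\label{sec trans}

The letters $a,b$ denote pairs of bodies. For $a=(i,j)$ with $i<j$ we put
\[
q_a=q_i-q_j,\qquad r_a=|q_a|,\qquad \gamma_a=m_im_j,\qquad \mu_a=\frac{m_im_j}{m_i+m_j}.
\]
Further, $m=\sum m_i$, $\gamma=\sum\gamma_a$ and $\rho=\|q\|$. The energy of \eqref{newton} is $H=\frac12\|\dot q\|^2-\sum\gamma_a/r_a$. Unless stated otherwise, $c,C,C_0,\dots$ are positive constants that depend only on $N$ and the masses.

\subsection{A dominant pair}

Several pairs may be close at the same time. We introduce weights which ensure that their contributions to the displacing function cannot cancel. Set
\[
\theta=\frac1{64N^2},\qquad \Gamma=\frac{2\sqrt{2N}}{\theta}.
\]
Assign to the pairs distinct numbers $A_a\in\{\Gamma,\Gamma^2,\Gamma^3,\dots\}$, once and for all, and let $A=\max A_a$. A set $S$ of bodies \emph{separates} a pair if it contains exactly one of its members.

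\begin{lem}\label{dominant}
Let $q\in\RN^{dN}$, $\delta>0$, and let $\sigma_b$ be numbers with
\begin{equation}\label{sigma}
\max(r_b,\delta/2)\leq\sigma_b\leq r_b+\delta .
\end{equation}
Then there are a pair $a$ with $\sigma_a\leq A^2\min_b\sigma_b$ and a set $S$ separating $a$ such that
\begin{equation}\label{cut}
A_b\sqrt{\sigma_a/\sigma_b}\leq\theta A_a\quad\text{for every other pair $b$ separated by $S$}.
\end{equation}
\end{lem}

\begin{proof}
Let $a$ maximize $k_b=A_b\sigma_b^{-1/2}$. Then $A\sigma_a^{-1/2}\geq\sigma_b^{-1/2}$ for all $b$, which is the first assertion. Consider the graph on the bodies whose edges are the pairs with $k_b>\theta k_a$. Suppose it contains a cycle, and let $b_1,b_2$ be the edges of the cycle with the largest and second largest value of $\sigma$. The triangle inequality and \eqref{sigma} give
\[
\sigma_{b_2}\leq\sigma_{b_1}\leq r_{b_1}+\delta\leq(N-1)\sigma_{b_2}+2\sigma_{b_2}\leq2N\sigma_{b_2}.
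\]
Hence $A_{b_1}/A_{b_2}$ lies between $\theta$ and $\sqrt{2N}/\theta$. This is impossible for two distinct powers of $\Gamma$, so the graph is a forest. Delete the edge $a$ and let $S$ be the component of one of its endpoints.
\end{proof}

\subsection{Smooth models}\label{subsec models}

A \emph{model} consists of a Riemannian manifold $(X,g)$, a smooth map $q:X\to\RN^{dN}$, smooth functions $\sigma_a>0$ and $f_a$ on $X$, and a vector field $Z$. We require that $\|dq(Y)\|\leq|Y|_g$ for all tangent vectors $Y$, and that
\begin{equation}\label{model}
|f_a|\leq\sqrt{\sigma_a},\qquad dq(Z)=q,\qquad |df_a(Z)|\leq2\sqrt{\sigma_a},\qquad |d\sigma_a(Z)|\leq\sigma_a .
\end{equation}
Its solutions $\xi(t)$ are those of the natural Hamiltonian system on $T^*X$ with energy
\[
H=\tfrac12|\dot\xi|_g^2-U,\qquad U=\sum_a\gamma_a/\sigma_a .
\]
A point of $X$ is \emph{good} if $|Z|_g\leq2\rho$ there, and if there are a pair $a$ and a tangent vector $Y$ at this point with
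\begin{equation}\label{good}
\begin{gathered}
\sigma_a\leq A^2\min_b\sigma_b,\qquad |Y|_g\leq3\sqrt{m\sigma_a},\qquad df_a(Y)\geq\tfrac12,\\
A_b\big(|df_b(Y)|+\sigma_b^{-1/2}|d\sigma_b(Y)|\big)\leq4\theta A_a\quad\text{for all }b\neq a.
\end{gathered}
\end{equation}

The first example is the usual softening of the potential. For $\delta>0$, the \emph{softened model} is $X=\RN^{dN}$ with the metric $\|dq\|^2$ and
\begin{equation}\label{soft}
\sigma_a=\sqrt{r_a^2+\delta^2},\qquad f_a=\frac{e\cdot q_a}{\sqrt{\sigma_a}},\qquad Z=q,
\end{equation}
where $e\in\RN^d$ is a fixed unit vector. Its flow is complete because $U$ is bounded.

\begin{lem}\label{softgood}
This is a model, and all its points are good.
\end{lem}

\begin{proof}
The gradient of $\sigma_a$ with respect to $q_a$ has length at most $1$. The gradient of $f_a$ is
\[
\sigma_a^{-1/2}\Big(e-\frac{(e\cdot q_a)\,q_a}{2\sigma_a^2}\Big).
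\]
It has length at most $\frac32\sigma_a^{-1/2}$, and its component along $e$ is at least $\frac12\sigma_a^{-1/2}$. This gives \eqref{model}, and clearly $|Z|_g=\rho$. Take $a$ and $S$ from Lemma \ref{dominant}. Let $Y$ translate the bodies in $S$ by $\pm\sqrt{\sigma_a}\,e$ and fix the others, with the sign chosen so that $dq_a(Y)=\sqrt{\sigma_a}\,e$. Then $|Y|_g\leq\sqrt{m\sigma_a}$ and $df_a(Y)\geq\frac12$. The bracket in \eqref{good} vanishes if $S$ does not separate $b$, and is at most $\frac52\sqrt{\sigma_a/\sigma_b}$ otherwise. Now apply \eqref{cut}.
\end{proof}

\subsection{Time-energy coordinates on a large sphere}

Consider any model. Since $d\rho(Z)=\rho$, the set $\Sigma_R=\{\rho=R\}\subset X$ is a smooth hypersurface for $R>0$. As in \cite{Levi,Schliessauf}, we use the time of arrival on it as a position and the energy as the conjugate momentum, up to sign. This leads to the central estimate of the paper.

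\begin{thm}\label{gate}
There is a constant $C_*\geq1$, the same for all models, with the following property. Let $L\subset T^*X$ be $\alpha$-rational, with $|H|\leq h$ and $\rho<R$ on $L$. Suppose that every solution starting on $L$ reaches $\Sigma_R$, and that on its first arrival it is at a good point and satisfies $\dot\rho\geq v>0$. Then
\[
v\leq C_*\big(\alpha^{-1}+h^{1/2}+R^{-1/2}\big).
\]
\end{thm}

\begin{proof}
We may assume that $v^2\geq4h$ and that $Rv^2$ exceeds a large constant. We then have to show $v\leq C/\alpha$.

By transversality, the first arrival time $t$ is a smooth function on $L$. Let $\xi$ be the point of arrival, and let $\eta$ be the restriction to $T_\xi\Sigma_R$ of the momentum at arrival. Define
\[
\cS:L\to T^*(\Sigma_R\times\RN),\qquad \cS(x)=(\xi,t;\eta,-H).
\]
The outward normal component of the velocity at arrival equals $\sqrt{2(H+U)-|\eta|^2}$. It is at least $v$, because $|d\rho|_g\leq1$. Thus $\cS(x)$ determines the state at time $t$, and hence $x$, in a smooth way. So $\cS$ is an embedding. By the Poincar\'e--Cartan integral invariant, $\eta\,d\xi-H\,dt$ has the same integral over the image of a loop in $L$ as the canonical form has over the loop itself. Therefore $\cS(L)$ is $\alpha$-rational.

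On $\cS(L)$ we have $|\eta|^2\leq2(H+U)-v^2\leq2U-v^2/2$. At a point of arrival, take $a$ and $Y$ from \eqref{good}. Since $U\leq\gamma A^2/\sigma_a$, we obtain
\begin{equation}\label{thin}
|\eta|\leq A\sqrt{2\gamma/\sigma_a},\qquad \sigma_a\leq\ell/2,\qquad\text{where }\ \ell=\frac{8\gamma A^2}{v^2}.
\end{equation}
Fix a smooth $\chi:\RN\to[0,1]$ with $\chi=1$ on $(-\infty,1]$, $\chi=0$ on $[2,\infty)$ and $|\chi'|\leq2$. Put
\[
F=\sum_bA_b\,f_b\,\chi(\sigma_b/\ell).
\]
Then $|F|\leq C\sqrt\ell$. For any tangent vector $Y_0$,
\[
\big|d\big(f_b\chi(\sigma_b/\ell)\big)(Y_0)\big|\leq|df_b(Y_0)|+4\sigma_b^{-1/2}|d\sigma_b(Y_0)|,
\]
and the left side vanishes if $\sigma_b\geq2\ell$. By \eqref{thin}, the cut-off in the term $b=a$ equals $1$ near $\xi$. Hence \eqref{good} and \eqref{model} yield
\[
dF(Y)\geq\tfrac12A_a-\tfrac12N^2\cdot16\theta A_a\geq\tfrac38,\qquad |dF(Z)|\leq C\sqrt\ell .
\]
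The vector $Y'=Y-R^{-1}d\rho(Y)Z$ is tangent to $\Sigma_R$, and $|Y'|_g\leq3|Y|_g$. Moreover $|d\rho(Y)|\leq|Y|_g\leq C\sqrt\ell$. As $Rv^2$ is large, we conclude that
\[
dF(Y')\geq\tfrac38-C\ell/R\geq\tfrac14 .
\]
On the other hand, by \eqref{good} and \eqref{thin}, every covector $\eta$ that occurs in $\cS(L)$ over $\xi$ satisfies
\[
|\eta(Y')|\leq C_2:=9A\sqrt{2\gamma m}.
\]
Two such covectors cannot differ by $9C_2\,d(F|_{\Sigma_R})$. So $9C_2F$, regarded as a function on $\Sigma_R\times\RN$, displaces $\cS(L)$. Theorem \ref{rigidity} gives $\alpha\leq C\sqrt\ell\leq C/v$.
\end{proof}

\section{The radial velocity}\label{sec radial}

Theorem \ref{gate} requires all orbits to be fast on the same sphere. We therefore show that a fast expansion cannot slow down. For a nonempty set $S$ of bodies with total mass $m_S$ and a unit vector $e$, let
\[
\lambda_{S,e}(q)=\frac1{\sqrt{m_S}}\sum_{i\in S}m_i\,e\cdot q_i,\qquad W(q)=\max_{S,e}\lambda_{S,e}(q).
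\]
The function $W$ is a norm. The Cauchy--Schwarz inequality and the sets with one element give
\begin{equation}\label{norms}
W(q)\leq\|q\|\leq\sqrt N\,W(q).
\end{equation}
It is a simple relative of the convex functions of Graf \cite{Graf} and Yafaev \cite{Yafaev}. The next lemma is a quantitative form of the cluster arguments of von Zeipel and of \cite{MarchalSaari}.

\begin{lem}\label{radial}
There is a constant $C_1$ with the following property. Let $q$ be a solution on $[0,T)$ of \eqref{newton}, or of the softened model with any $\delta>0$. Let $V>0$ satisfy $V^2\geq8|H|$, and suppose that for some $t_1<T$
\begin{equation}\label{fast}
W(q(t_1))>W(q(0))+C_1V^{-2}+Vt_1 .
\end{equation}
Then $\rho(t)\geq V(t-t_1)/2$ on $[t_1,T)$, and
\[
\dot\rho(t)\geq V/8\qquad\text{whenever}\quad\rho(t)\geq2\max_{[0,t_1]}\rho .
\]
\end{lem}

\begin{proof}
Suppose $\lambda_{S,e}(q)=W(q)>0$, and let $i\in S$, $j\notin S$. Comparison of $S$ with $S\setminus\{i\}$ and with $S\cup\{j\}$ gives
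\[
e\cdot q_i\geq\frac{W(q)}{\sqrt{m_S}+\sqrt{m_S-m_i}},\qquad
e\cdot q_j\leq\frac{W(q)}{\sqrt{m_S}+\sqrt{m_S+m_j}} .
\]
Hence $|q_i-q_j|\geq cW(q)$. The forces within $S$ cancel, so $|\lambda_{S,e}(\ddot q)|\leq C_0W(q)^{-2}$ at this configuration.

Put $w(t)=W(q(t))$. At each time with $w>0$, the function $w$ is thus touched from below by a smooth function whose second derivative there is at least $-C_0w^{-2}$. It follows that $w$ plus a second primitive of $C_0w^{-2}$ is convex on every interval where $w>0$. Indeed, after adding $\varepsilon t^2$ and subtracting any affine function, it can have no interior maximum. On such an interval the right derivatives therefore satisfy
\begin{equation}\label{almostconvex}
\dot w(t)\geq\dot w(t_0)-C_0\int_{t_0}^tw^{-2}\,ds,\qquad t\geq t_0 .
\end{equation}

Let $C_1=8C_0$ and $w_0=w(0)+C_1V^{-2}$. Let $t_0<t_1$ be the last time with $w(t_0)=w_0+Vt_0$. Then $\dot w(t_0)\geq V$. Consider the maximal interval beginning at $t_0$ on which $w(t)\geq w_0+V(t-t_0)/2$. It contains $[t_0,t_1]$, and on it \eqref{almostconvex} gives
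\[
\dot w\geq V-\frac{2C_0}{Vw_0}\geq\frac34V .
\]
So this interval is all of $[t_0,T)$. In view of \eqref{norms}, this proves the first assertion and shows that $\|\dot q\|\geq V/2$ on $[t_1,T)$.

On $[t_1,T)$ the Lagrange--Jacobi identity, with $\sigma_a=r_a$ in the Newtonian case, now yields
\[
\frac12\frac{d^2}{dt^2}\rho^2=\|\dot q\|^2-\sum_a\frac{\gamma_ar_a^2}{\sigma_a^3}\geq\frac12\|\dot q\|^2+H\geq0 .
\]
If $\rho(t)\geq2\max_{[0,t_1]}\rho$, then $0<t-t_1\leq2\rho(t)/V$. By convexity,
\[
2\rho(t)\dot\rho(t)\geq\frac{\rho(t)^2-\rho(t_1)^2}{t-t_1}\geq\frac38V\rho(t).\qedhere
\]
\end{proof}

\section{Binary collisions}\label{sec binary}

Near a binary collision the softened model deflects orbits in directions that Newton's equations do not allow. For Theorem \ref{short2} we need a model without this defect. We soften the equations only after a Kustaanheimo--Stiefel transformation \cite{KS}, applied to all pairs at once as in Heggie's global regularization \cite{Heggie}.

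\subsection{A regularized model}

Let $d=3$. Identify $\RN^3$ with the imaginary quaternions and put $\kappa(w)=\bar w\,\ii\,w$ for $w\in\mathbb H$. The fibres of $\kappa$ are the orbits of the rotations $w\mapsto e^{\ii\vartheta}w$, and
\begin{equation}\label{hopf}
|\kappa(w)|=|w|^2,\qquad |d\kappa|^2+4\langle\ii w,dw\rangle^2=4|w|^2|dw|^2 .
\end{equation}
For $d=2$, take $w\in\mathbb C$ and $\kappa(w)=w^2$, replace the rotations by $w\mapsto\pm w$, and delete all terms $\langle\ii w,\cdot\,\rangle$. Nothing else changes below.

Let $Q=\{q\in\RN^{dN}:\Delta(q)>0\}$ and
\[
X=\{(q,(w_a)_a):\ q\in Q,\ \kappa(w_a)=q_a\text{ for all pairs }a\}.
\]
At a point of $Q$ the colliding pairs are disjoint, so their differentials $dq_a$ are independent. For all other pairs $d\kappa$ is surjective. Hence $X$ is a manifold. The projection $X\to Q$ is proper.

Choose a smooth function $\sigma$ on $[0,\infty)$ with $0\leq\sigma'\leq1$, $\sigma(r)\geq\max(r,\frac12)$, and $\sigma(r)=r$ for $r\geq1$. For $\delta>0$, the \emph{regularized model} is given by
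\begin{gather*}
\sigma_a=\delta\,\sigma(|w_a|^2/\delta),\qquad f_a=\operatorname{Re}w_a,\qquad Z=(q,(w_a/2)_a),\\
g=\|dq\|^2+4\sum_a\mu_a\Big(\langle\ii w_a,dw_a\rangle^2+(\sigma_a-r_a)|dw_a|^2\Big).
\end{gather*}
Since $\|dq\|^2\geq\mu_a|dq_a|^2$, identity \eqref{hopf} gives $g\geq4\mu_a\sigma_a|dw_a|^2$. So $g$ is a Riemannian metric. Properties \eqref{sigma} and \eqref{model} are immediate.

\begin{lem}\label{reggood}
Let $K\subset Q$ be compact and $R>0$. For small $\delta$, all points of $\Sigma_R$ over $K$ are good.
\end{lem}

\begin{proof}
We have $|Z|_g^2\leq R^2+C\delta^2$. If all $r_b\geq\delta$, take $a$ and $S$ from Lemma \ref{dominant}. Otherwise take a pair with $r_a<\delta$, so that $\sigma_a\leq\delta\leq2\min_b\sigma_b$, and let $S$ consist of one of its bodies. The other pairs separated by $S$ then have distances bounded below in terms of $K$, so \eqref{cut} holds for small $\delta$. In both cases, the separated pairs $b\neq a$ have $\sigma_b=r_b\geq\delta$.

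Define $Y$ as follows. Put $dw_a(Y)=1$. Translate the bodies in $S$ by the vector $\pm d\kappa_{w_a}(1)$, of length at most $2\sqrt{r_a}$, so that $dq_a(Y)=d\kappa_{w_a}(1)$. For the other separated pairs, let $dw_b(Y)$ be the preimage of $dq_b(Y)$ orthogonal to $\ii w_b$. For the remaining pairs, put $dw_b(Y)=0$. Then $Y$ is tangent to $X$, $df_a(Y)=1$, and $|Y|_g^2\leq4mr_a+4\mu_a\sigma_a\leq8m\sigma_a$. For separated $b\neq a$, \eqref{hopf} gives $|df_b(Y)|\leq\sqrt{\sigma_a/\sigma_b}$ and $|d\sigma_b(Y)|\leq2\sqrt{\sigma_a}$. Now \eqref{good} follows from \eqref{cut}.
\end{proof}

Rotating a single $w_a$ preserves $g$ and $U$. The associated first integral is $4\mu_a\sigma_a\langle\ii w_a,\dot w_a\rangle$. A solution is \emph{horizontal} if all these integrals vanish.

Let $\cA$ be a set of disjoint pairs, and consider a region in which all other pairs have $r_b>\delta$. Let $y$ be the configuration obtained by moving the two bodies of each pair in $\cA$ to their centre of mass. By \eqref{hopf},
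\[
g=\|dy\|^2+4\sum_{a\in\cA}\mu_a\sigma_a|dw_a|^2+4\sum_{b\notin\cA}\mu_b\langle\ii w_b,dw_b\rangle^2 .
\]
Along a horizontal solution the last sum vanishes to second order, so it does not contribute to the Euler--Lagrange equations. In particular, horizontal solutions project to solutions of \eqref{newton} while all distances exceed $\delta$. In general, put
\[
G=\sum_{b\notin\cA}\frac{\gamma_b}{r_b},\qquad u_a=\sigma_a\dot w_a,\qquad E_a=\frac{2\mu_a|u_a|^2-\gamma_a}{\sigma_a}.
\]
Then
\begin{equation}\label{energy}
H=\tfrac12\|\dot y\|^2+\sum_{a\in\cA}E_a-G,\qquad \ddot y=\nabla_yG .
\end{equation}
Give each pair $a\in\cA$ its own fictitious time $s$, with derivative denoted by a prime. The remaining equations are
\begin{equation}\label{ks}
w_a'=u_a,\quad 4\mu_au_a'=E_a\nabla_{w_a}\sigma_a+\sigma_a\nabla_{w_a}G,\quad E_a'=\langle u_a,\nabla_{w_a}G\rangle,\quad t'=\sigma_a .
\end{equation}
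Horizontal lifts of Newtonian solutions satisfy the same equations with $\sigma_a=|w_a|^2$. Note that
\begin{equation}\label{errors}
\sigma_a=|w_a|^2+O(\delta),\qquad\nabla_{w_a}\sigma_a=2w_a+O(\sqrt\delta).
\end{equation}
Finally, regard $G$ as a function of $y$ and $(q_a)_{a\in\cA}$. Then $\p_{q_a}G$ is $\mu_a$ times the difference of the outer gravitational fields at the two bodies of $a$. Hence
\begin{equation}\label{tidal}
\p_{q_a}G=0\quad\text{whenever }q_a=0 .
\end{equation}

\subsection{Comparison with Newton's equations}

Continuous dependence through simultaneous binary collisions is due to Sim\'o and Lacomba \cite{SimoLacomba}. We need a version that includes the parameter $\delta$, so we give a proof. Below, $\langle q,\dot q\rangle=\sum m_i\,q_i\cdot\dot q_i$.

\begin{lem}\label{shadow}
Let $K\subset Q$ be compact, and let $q^\nu:[0,t_\nu]\to K$ be solutions of \eqref{newton} with $t_\nu$ bounded. Let $\hat q^\nu$ be projections of horizontal solutions of regularized models with $\delta_\nu\to0$. Suppose that the initial values of both sequences converge to the same $x\in\cP$. Then $\hat q^\nu$ exists on $[0,t_\nu]$ for large $\nu$, and
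\[
\max_{[0,t_\nu]}\Big(\|q^\nu-\hat q^\nu\|+\big|\langle q^\nu,\dot q^\nu\rangle-\langle\hat q^\nu,\dot{\hat q}^\nu\rangle\big|\Big)\to0 .
\]
\end{lem}

\begin{proof}
Let $K'\subset Q$ be a compact neighbourhood of $K$, with $\Delta\geq2r_0>0$ on $K'$. A solution of the model exists as long as its projection stays in $K'$. In this proof, constants may depend on $K'$, $x$ and $\sup t_\nu$, and all time intervals are intersected with $[0,t_\nu]$. It suffices to prove the assertion along a subsequence of any given subsequence.

\emph{Step 1: Bounds.} Consider a member of either sequence while it stays in $K'$. At each time the pairs with $r_a<r_0$ are disjoint and may be taken as $\cA$. If any pair has $E_a<-\gamma_a/r_0$, then it belongs to $\cA$ and $|\dot q_a|\leq C\sigma_a^{-1/2}$. In this case \eqref{tidal} gives
\[
|\dot E_a|=|\dot q_a\cdot\p_{q_a}G|\leq Cr_a\sigma_a^{-1/2}\leq C .
\]
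Hence $E_a\geq-C$ for all pairs at all times. Every point of $K'$ has a neighbourhood in which a fixed $\cA$ can be used and $G$ is bounded. There \eqref{energy} bounds $\dot y$, $E_a$ and hence $u_a$ for $a\in\cA$. Since $r_a|\dot q_a|^2\leq4|u_a|^2$, the functions
\[
y,\qquad r_a^{1/2}q_a,\qquad \beta_a:=r_aq_a
\]
are uniformly Lipschitz in $t$ there. In particular, both sequences are equicontinuous while in $K'$. We may assume that $t_\nu\to t_*$ and that the $q^\nu$, extended as constants after $t_\nu$, converge uniformly to a path $q^*$ on $[0,t_*]$.

\emph{Step 2: Collisions are isolated.} Let $t_0$ be a collision time of $q^*$, and let $\cA$ consist of the pairs colliding at $t_0$. Fix a small product of balls in the variables $y,(q_a)_{a\in\cA}$, centred at $q^*(t_0)$, on whose closure $G$ is smooth. Constants may now depend on it. Let $J=[t_0-\tau,t_0+\tau]$, and consider a member of either sequence that is close to $q^*(t_0)$ on $J$. Then $|w_a|$ is small, $2\mu_a|u_a|^2$ is close to $\gamma_a$, and $u_a'$ is bounded. Therefore
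\[
r_a''=2|u_a|^2+2\langle w_a,u_a'\rangle\geq c .
\]
So $r_a(s)\geq c(s-s_0)^2$, where $s_0$ is the minimum point of $r_a$ in the interval. As $t'\geq r_a$, we find that
\begin{equation}\label{cube}
|s_2-s_1|\leq C\,|t(s_2)-t(s_1)|^{1/3}.
\end{equation}
For $q^\nu$ we also have $|t(s)-t(s_0)|\leq r_a(s)|s-s_0|\leq Cr_a(s)^{3/2}$. Thus $t_0$ is the only collision time of $q^*$ in $J$ if $\tau$ is small. It follows that $q^*$ has finitely many collision times.

Between these times, ordinary continuous dependence for \eqref{newton} applies. It remains to pass through one of them.

\emph{Step 3: Passing a collision.} Suppose that the assertion holds up to any time before $t_0$, and that the positions and velocities of the two sequences have the same limits at $t_0-\tau$ for every small $\tau>0$. By equicontinuity, both sequences stay close to $q^*(t_0)$ on $J$. Drop the index $\nu$ and mark the variables of the model by a hat. Let $\varepsilon$ be $\sqrt{\delta}$ plus the distance between the two states $(y,\dot y,(w_a,u_a,E_a)_{a\in\cA})$ at time $t_0-\tau$. With a suitable choice of the lift of $q^\nu$, we have $\varepsilon\to0$. Put
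\[
D=\max_J\Big(\|y-\hat y\|+\sum_{a\in\cA}|\beta_a-\hat\beta_a|\Big).
\]
The constants below do not depend on $\tau$. Taking the scalar product of $\beta_b-\hat\beta_b$ with $q_b-\hat q_b$ shows that
\[
(|q_b|+|\hat q_b|)\,|q_b-\hat q_b|\leq2|\beta_b-\hat\beta_b| .
\]
Together with \eqref{tidal}, this implies that the first derivatives of $G$ with respect to variables other than $q_b$ are Lipschitz functions of $\beta_b$. In particular, \eqref{energy} gives
\[
\|y-\hat y\|+\|\dot y-\dot{\hat y}\|\leq C(\varepsilon+\tau D)\quad\text{on }J .
\]

Now fix $a\in\cA$ and regard $y$ and the $\beta_b$, $b\neq a$, as given Lipschitz functions of $t$. The Newtonian version of \eqref{ks} then becomes an equation for $z=(w_a,u_a,E_a,t)$ with a uniformly Lipschitz right-hand side. By \eqref{errors}, $\hat z$ solves this equation up to an error $C(\varepsilon+D)$. Start both fictitious times at $0$ at time $t_0-\tau$. Gronwall's inequality and \eqref{cube} give
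\[
|z(s)-\hat z(s)|\leq D':=C(\varepsilon+\tau^{1/3}D)
\]
as long as both real times are in $J$. Given $t\in J$, apply this at the smaller of the two fictitious times at which $t$ is reached. One solution is then at real time $t$, and the other at a real time within $D'$ of $t$. Since $\beta_a$ and $\hat\beta_a$ are Lipschitz in real time, we get $|\beta_a(t)-\hat\beta_a(t)|\leq CD'$.

Altogether $D\leq C(\varepsilon+\tau^{1/3}D)$. For a small fixed $\tau$ this gives $D\leq C\varepsilon\to0$. By \eqref{cube}, the two fictitious times belonging to the same $t$ differ by $O(\varepsilon^{1/3})$. So the two states at equal real times approach each other uniformly on $J$. This gives the assertion on $J$, because
\[
\langle q,\dot q\rangle=\langle y,\dot y\rangle+2\sum_{a\in\cA}\mu_a\langle w_a,u_a\rangle+O(\sqrt\delta).
\]
At $t_0+\tau$ the path $q^*$ has no collision. So positions and velocities again have the same limits there, and we can proceed to the next collision time.
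\end{proof}

\section{Proof of the main results}\label{sec proof}

We can now give the complete statements. Since every nonempty open subset of $\cP$ contains a rational torus, the first one implies Theorem \ref{short1}.

\begin{thm}\label{main1}
There is a constant $C$, depending only on $N$ and the masses, with the following property. Every $\alpha$-rational $L\subset\cP$ on which $|H|\leq h$ contains a point $x$ such that
\begin{equation}\label{limit}
\|q(t;x)\|\leq C\Big(\|q(0;x)\|+\alpha^2+\big(\alpha^{-1}+h^{1/2}\big)\,t\Big)\qquad\text{for }0\leq t<T(x).
\end{equation}
\end{thm}

\begin{thm}\label{main2}
Let $d\in\{2,3\}$ and $N\geq3$. Every nonempty open subset of $\cP$ on which $T$ is bounded meets $\cT$. Consequently, the following sets are of first category:
\begin{enumerate}[label=(\alph*)]
\item the set of $x\in\cP\setminus\overline\cT$ with $T(x)<\infty$;
\item for any continuous $\omega:[0,\infty)\to(0,\infty)$, however rapidly decreasing, the set of $x\in\cP$ with $T(x)<\infty$ and
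\[
\Delta(q(t;x))\geq\omega(\|q(t;x)\|)\qquad\text{for }0\leq t<T(x).
\]
\end{enumerate}
\end{thm}

Each proof applies Theorem \ref{gate} to one of the two models.

\subsection{Slow orbits of the softened model}

\begin{proof}[Proof of Theorem \ref{main1}]
Put $h_1=h+\alpha^{-2}$ and $V=32C_*\sqrt{h_1}$. For small $\delta$, the energy of the softened model is at most $h_1$ in absolute value on $L$. Fix such a $\delta$.

Suppose that every solution of the model starting on $L$ satisfies \eqref{fast} at some time $t_1$. This is an open condition and $L$ is compact, so the times $t_1$ can be chosen in a bounded interval. Choose $R\geq\alpha^2$ larger than twice the maximum of $\rho$ over all these solutions on that interval. By Lemma \ref{radial}, each of them reaches $\Sigma_R$, and does so with $\dot\rho\geq V/8$. Lemma \ref{softgood} and Theorem \ref{gate} now give
\[
4C_*\sqrt{h_1}=V/8\leq C_*\big(\alpha^{-1}+\sqrt{h_1}+R^{-1/2}\big)\leq3C_*\sqrt{h_1},
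\]
a contradiction.

Hence there is $x_\delta\in L$ whose solution $q_\delta$ satisfies
\[
W(q_\delta(t))\leq W(q_\delta(0))+C_1V^{-2}+Vt\qquad\text{for all }t\geq0 .
\]
Along a sequence $\delta\to0$ we have $x_\delta\to x\in L$. The softened vector fields converge to the Newtonian one in $\mathcal C^1$ on compact subsets of $\cP$. So $q_\delta(t)\to q(t;x)$ for every $t<T(x)$. Now \eqref{limit} follows from \eqref{norms}, because $V^{-2}\leq\alpha^2$ and $V\leq C(\alpha^{-1}+h^{1/2})$.
\end{proof}

\subsection{Global solutions of Newton's equations}

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose that $T\leq n$ on a closed ball $B\subset\cP$ which is disjoint from $\cT$. Choose an $\alpha$-rational torus $L$ in the interior of $B$, and let $h=\max_B|H|$. Collisions have measure zero \cite{Saari73,FKcoll}. By von Zeipel's theorem, the set $B'$ of points of $B$ with unbounded solution is therefore dense in $B$.

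Fix $V>10C_*(\alpha^{-1}+h^{1/2}+1)$ and put
\[
W_1=\max_BW+C_1V^{-2}+Vn+1,\qquad R=2\sqrt N\,W_1+1 .
\]
For $x\in B'$, condition \eqref{fast} holds at the first time when $W=W_1$. By \eqref{norms} and Lemma \ref{radial}, all solutions starting in $B'$ satisfy
\begin{equation}\label{uniform}
\dot\rho\geq V/8\qquad\text{whenever }\rho\geq R-1 .
\end{equation}
Follow each of them until it first reaches $\rho=R+1$, and let $K$ be the closure of the union of these arcs. Since $B$ is compact and disjoint from $\cT$, definition \eqref{triple} shows that $K$ is a compact subset of $Q$. Let $K'\subset Q$ be a compact neighbourhood of $K$.

Lift $L$ to the manifold $X$ of Section \ref{sec binary} by setting
\[
\tilde L=\{(\xi,\,p\circ dq_\xi):\ (q(\xi),p)\in L\}\subset T^*X .
\]
Over collision-free configurations, $X$ is a bundle with compact fibres. So $\tilde L$ is a compact embedded submanifold without boundary, of dimension $\dim X$. The canonical form on $\tilde L$ is the pull-back of that on $L$. Hence $\tilde L$ is $\alpha$-rational. For small $\delta$, the solutions of the regularized model starting on $\tilde L$ are horizontal, have $|H|\leq h$, and their projections have initial values in $L$.

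We claim that for small $\delta$ each of these solutions reaches $\Sigma_R$, and that its first arrival lies over $K'$ and has $\dot\rho\geq V/10$. Otherwise there are counterexamples $\hat q^\nu$ with $\delta_\nu\to0$, whose initial values converge to some $x\in L$. Choose Newtonian solutions $q^\nu$ with initial values in $B'$ tending to $x$. Let $t_\nu<n$ be the first time with $\|q^\nu\|=R+1$. By Lemma \ref{shadow}, for large $\nu$ the path $\hat q^\nu$ stays in $K'$ on $[0,t_\nu]$ and reaches $\rho=R$ there. At its first arrival $\|q^\nu\|=R+o(1)$. So \eqref{uniform} and the same lemma show that its radial velocity is at least $V/8-o(1)$. This proves the claim.

By Lemma \ref{reggood}, Theorem \ref{gate} applies to $\tilde L$ for small $\delta$. It gives $V/10\leq C_*(\alpha^{-1}+h^{1/2}+1)$, contrary to the choice of $V$. This proves the first assertion.

The function $T$ is lower semicontinuous, so the sets $\{T\leq n\}$ are closed. By what we have shown, they are nowhere dense in the open set $\cP\setminus\overline\cT$. This gives (a). The intersection of the set in (b) with $\{T\leq n\}$ is closed, by continuous dependence on initial values. By \eqref{triple}, none of its interior points can belong to $\cT$. So its interior is empty, and (b) follows.
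\end{proof}

\end{document}
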